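\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[authoryear]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{remark}{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{\bf Chaos in temperature for colorings and independent sets\\ of sparse random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
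We study how the antiferromagnetic Potts model and the hard-core model on a sparse Erd\H{o}s--R\'enyi graph respond to a change of temperature. We prove that both are chaotic, at every average degree and every pair of distinct temperatures. Two $q$-colorings sampled at different temperatures are asymptotically uncorrelated: every entry of their overlap matrix tends to $1/q^2$. Two independent sets sampled at different fugacities intersect in a deterministic fraction of the vertices, equal to the fraction forced by the local geometry of the graph. We also treat the case where one sample is a uniformly random ground state, and the case of two different models on the same graph. It follows that at large degree and low temperature the Potts measure is a discontinuous function of the temperature in transport distance. The proof combines an interpolation bound with a cavity computation, which places the long-range correlations of the two systems in almost orthogonal parts of an Efron--Stein decomposition.
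\end{abstract}

\section{Introduction}

Chaos in temperature is the prediction, due to \citet{FH86} and \citet{BM87}, that an arbitrarily small change of temperature reorganizes the equilibrium states of a glassy system. For models on sparse random graphs it has been derived by the replica method \citep{PR10}, and by following Gibbs states adiabatically with the cavity method \citep{KZ10,ZK10}. It matters for optimization and sampling: a chaotic system that has been equilibrated at one temperature has to be equilibrated again at the next one.

The rigorous theory has developed mostly for fully connected Gaussian models. After partial results of \citet{CP13} and \citet{Chen14}, chaos was established by \citet{Pan16} for generic even $p$-spin models, and recently by \citet{AL26} for the Sherrington--Kirkpatrick model at all pairs of distinct temperatures. \citet{GGH26} study the phenomenon for directed polymers. It is not universal, since it fails for pure spherical models at low temperature \citep{Sub17}. On sparse graphs the available results concern chaos in \emph{disorder}, where part of the graph or of the couplings is resampled \citep{CP18,CKS24,HPP24}. A change of temperature brings in no fresh randomness, so these results do not apply to it.

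We consider here two basic models on a sparse random graph. Fix $d>0$. Let $\G$ be the multigraph on $[n]$ with a Poisson number of edges of mean $dn/2$, whose endpoints are independent and uniform. The \emph{antiferromagnetic Potts model} and the \emph{hard-core model} are the measures
\begin{equation}\label{eq:models}
\mu(\sigma)=\frac1Z\prod_{ij\in\G}e^{-\beta\one\{\sigma_i=\sigma_j\}},\quad \sigma\in[q]^n,
\qquad\quad
\mu(\sigma)=\frac1Z\,\lambda^{\sum_i\sigma_i}\prod_{ij\in\G}(1-\sigma_i\sigma_j),\quad \sigma\in\{0,1\}^n .
\end{equation}
Here $q\ge2$, $\beta>0$ is the inverse temperature, and $\lambda>0$ is the fugacity. We draw two configurations on the same graph, with different parameters, and ask how much they have in common.

These models have no Gaussian couplings to integrate by parts, and no gauge symmetry. Moreover, part of the correlation between the two samples does survive. For instance, an isolated vertex is more likely to be occupied than a vertex of large degree, whatever the fugacity. One has to separate this local effect from the long-range order of the glassy phase.

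We prove that the local effect is all that survives. The overlap of the two samples converges to a constant, which is expressed through marginals on the Poisson Galton--Watson tree and is trivial for colorings. No assumption is made on the degree or on the structure of the Gibbs measures. We know of no earlier proof of chaos in temperature in the glassy phase of either model.

Section~\ref{sec:setup} defines the overlap and the local marginals, and Section~\ref{sec:main} states the results. Section~\ref{sec:tools} introduces the tools. The proofs occupy Sections~\ref{sec:proof}, \ref{sec:decoupling} and~\ref{sec:local}, with one estimate deferred to the appendix.

\section{The overlap, the local tree and the local marginals}\label{sec:setup}

\subsection{The overlap}
A \emph{system} is one of the models~\eqref{eq:models} with a choice of parameters. We also allow \emph{zero temperature}, meaning $\lambda=\infty$, or $\beta=\infty$ with $q\ge3$. In that case $\mu$ is uniform on the ground states, that is, on the maximum independent sets or on the colorings with the fewest monochromatic edges, and $Z$ is the number of ground states.

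We always consider two systems on the same graph, and mark the quantities of the second with a prime. Given $\G$, the samples $\sigma\sim\mu$ and $\sigma'\sim\mu'$ are independent, and $\langle\cdot\rangle$ is the average over them. Their \emph{overlap} is the matrix
\[
R(a,b)=\frac1n\sum_{i=1}^n\one\{\sigma_i=a,\ \sigma'_i=b\}.
\]
Convergence in probability refers to $\E\langle\cdot\rangle$. To each system we attach the number
\begin{equation}\label{eq:rate}
\varrho=\frac{1-e^{-\beta}}{q-1+e^{-\beta}}\quad\text{(Potts)},\qquad\qquad
\varrho=\frac{1+\lambda}{1+2\lambda}\quad\text{(hard-core)},
\end{equation}
extended by continuity to zero temperature. It lies in $(0,1)$ and is strictly monotone in $\beta$ or $\lambda$. Two systems are \emph{separated} if one is Potts and the other hard-core, or if they are of the same kind and $\varrho\ne\varrho'$. In particular, two copies of one model at distinct temperatures or fugacities are separated.

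\subsection{The local tree}
For $\ell\ge1$, the ball $B_\ell(i)$ is the graph rooted at $i$ formed by the edges that have an endpoint at distance less than $\ell$ from $i$. Its isomorphism class $\tau_\ell(i)$ is the \emph{type} of $i$, and $n_\tau$ is the number of vertices of type $\tau$. Let $\T$ be the Galton--Watson tree with Poisson$(d)$ offspring, let $\T_\ell$ be its truncation at depth $\ell$, and put $\pi(\tau)=\P(\T_\ell\cong\tau)$. We use two standard facts.
\begin{itemize}
\item[(L1)] For every rooted tree $\tau$ of depth at most $\ell$, $n_\tau/n\to\pi(\tau)$ in probability. The analogous statement holds if the vertices carry i.i.d.\ marks. The size of $B_\ell(i)$ has bounded second moment, and its mean number of vertices is at most $c_\ell=\sum_{t\le\ell}d^t$. See \citet{vdH24}.
\item[(L2)] Adding one edge changes the set $\{i:\tau_\ell(i)=\tau\}$ by $O(1)$ elements. Indeed, an affected vertex is joined to the edge by a path of length less than $\ell$ along which the degrees are at most the maximum degree of $\tau$. Hence $\P(|n_\tau/n-\pi(\tau)|>\delta)$ is exponentially small in $n$.
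\end{itemize}

\subsection{The local marginals}
Let $p_\sigma(a\mid\tau)$ be the fraction of the vertices of type $\tau$ that have spin $a$ in $\sigma$. This quantity converges even in the glassy phase.

\begin{proposition}\label{prop:local}
Fix a system at positive temperature. For every $\ell$, every tree $\tau$ of depth at most $\ell$ and every spin $a$, $p_\sigma(a\mid\tau)$ converges in probability to a constant $p_\ell(a\mid\tau)$. For the Potts model this constant is $1/q$.
\end{proposition}

The proof is in Section~\ref{sec:local}. We set $p_\ell(a\mid\tau)=0$ if $\tau$ is not a tree. Summing over the extensions of a type shows that $p_\ell(a\mid\T_\ell)$ is a bounded martingale in $\ell$. We call its limit $p(a\mid\T)$ the \emph{local marginal}.

\section{Chaos between separated systems}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $d>0$ and consider two separated systems, the second of which is at positive temperature. Then for all spins $a,b$,
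\begin{equation}\label{eq:main}
\lim_{\ell\to\infty}\limsup_{n\to\infty}\
\E\Big\langle\Big(R(a,b)-\frac1n\sum_{i=1}^n\one\{\sigma_i=a\}\,p'_\ell\big(b\mid\tau_\ell(i)\big)\Big)^2\Big\rangle=0 .
\end{equation}
If both systems are at positive temperature, then
\begin{equation}\label{eq:limit}
R(a,b)\longrightarrow \E\big[p(a\mid\T)\,p'(b\mid\T)\big]\qquad\text{in probability.}
\end{equation}
\end{theorem}

In words, the two spins at a random vertex are conditionally independent given the neighborhood of that vertex.

\begin{remark}
With probability bounded away from zero, $\G$ has no loops or multiple edges. Conditioned on this event, it is within $o(1)$ of $G(n,d/n)$ in total variation. Hence Proposition~\ref{prop:local}, Theorem~\ref{thm:main} and Corollaries~\ref{cor:potts} and~\ref{cor:hc} hold for $G(n,d/n)$ as well.
\end{remark}

The closest antecedent of our argument is the work of \citet{CP13}. They derive chaos from the presence of two Gaussian components of the Hamiltonian whose strengths in the two systems are not proportional. In our setting this role is played by small trees that already occur in the graph. We analyze them spectrally, in the spirit of the approach of \citet{Cha09} to disorder chaos, and do not use Ghirlanda--Guerra identities.

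\subsection{Consequences}

\paragraph{Colorings.} Since the local marginals of the Potts model are uniform, Theorem~\ref{thm:main} gives the following.

\begin{corollary}\label{cor:potts}
Let $q\ge2$ and $d>0$. For any two distinct $\beta,\beta'\in(0,\infty)$ and all colors $a,b$, we have $R(a,b)\to1/q^2$ in probability. If $q\ge3$ and $\beta=\infty>\beta'$, then $R(a,b)-\#\{i:\sigma_i=a\}/(qn)\to0$ in probability.
\end{corollary}

When the graph is $q$-colorable, the second statement compares a uniformly random proper coloring with a sample at any positive temperature. The latter splits every color class of the former into $q$ asymptotically equal parts.

\paragraph{Independent sets.} Write $p_\lambda(\T)=p(1\mid\T)$ for the local marginal at fugacity $\lambda$.

\begin{corollary}\label{cor:hc}
Let $d>0$, and let $I,I'$ be hard-core samples at distinct fugacities $\lambda,\lambda'\in(0,\infty)$. Then $|I\cap I'|/n\to\E[p_\lambda(\T)p_{\lambda'}(\T)]$ in probability.
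\end{corollary}

\paragraph{Discontinuity in temperature.} The next result shows that Corollary~\ref{cor:potts} can fail at equal temperatures, and turns this into a statement about transport. Let $W(\mu,\mu')$ be the minimum, over couplings of $\mu$ and $\mu'$, of the expected fraction of vertices at which the two samples differ. Chaos in this type of distance has been studied for perturbations of the disorder, as an obstruction to stable sampling \citep{AMS23,HPP24}.

\begin{corollary}\label{cor:transport}
Let $q\ge2$ and $d\ge2q\log q$. For every sufficiently large $\beta<\infty$ there is $c>0$ such that the Potts measures satisfy
\[
\liminf_{n\to\infty}\E\,W(\mu_\beta,\mu_{\beta'})\ge c\qquad\text{for every }\beta'\in(0,\infty)\setminus\{\beta\}.
\]
\end{corollary}

\begin{proof}
Let $C_{ij}=\mu_\beta(\sigma_i=\sigma_j)$, with $i,j$ independent and uniform. The statistic $Q=\sum_{a,b}R(a,b)^2$ is the fraction of ordered pairs of vertices that are monochromatic in both samples. Altering a fraction $w$ of one sample changes it by at most $2w$. Its mean is $\E C_{ij}^2$ at temperatures $(\beta,\beta)$, and $q^{-2}+o(1)$ at $(\beta,\beta')$. Since $\E C_{ij}\ge1/q$,
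\[
2\,\E W(\mu_\beta,\mu_{\beta'})\ge \E C_{ij}^2-q^{-2}-o(1)\ge\E(C_{ij}-1/q)^2-o(1).
\]
It remains to bound the right-hand side from below. We have $q(1-1/q)^{d/2}<1$, so a union bound gives $c_0=c_0(q,d)>0$ such that, with high probability, every coloring has at least $c_0n$ monochromatic edges. On the other hand, removing one edge shows that the mean number of monochromatic edges under $\mu_\beta$ is
\[
\frac{dn}{2}\,\E\,\frac{e^{-\beta}C_{ij}}{1-(1-e^{-\beta})C_{ij}} .
\]
If $C_{ij}\to1/q$ in $L^2$ along a subsequence, then $c_0\le\frac d2e^{-\beta}/(q-1+e^{-\beta})$. This is false for large $\beta$.
\end{proof}

\section{Correlation matrices, noise and probes}\label{sec:tools}

\subsection{Notation and spectral decompositions}
Put $h(a,b)=\one\{a=b\}$ for a Potts system and $h(a,b)=\one\{a=b=0\}$ for a hard-core system. The \emph{correlation matrices} of the two systems are
\[
C_{ij}=\langle h(\sigma_i,\sigma_j)\rangle,\qquad C'_{ij}=\langle h'(\sigma'_i,\sigma'_j)\rangle .
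\]
For $n\times n$ matrices we write $(Y,Y')=n^{-2}\sum_{i,j}Y_{ij}Y'_{ij}$, $\|Y\|^2=(Y,Y)$ and $\tn{Y}^2=\E\|Y\|^2$. Let $\Pi_\ell$ be the orthogonal projection of $\mathbb R^n$ that averages a vector over each type class at depth $\ell$, and let $\Pi_\ell^\perp=\mathrm{Id}-\Pi_\ell$.

The multiplicities of the possible edges $e$ are independent Poisson variables, whose means $\nu(e)$ add up to $dn/2$. Functions of $\G$ therefore have an orthonormal basis of products of Charlier polynomials, indexed by multi-indices $\alpha=(\alpha_e)$. Let $N$ be the operator that multiplies such a basis element by its degree $|\alpha|$. Writing $\nabla_ef=f(\G+e)-f(\G)$, we have
\begin{equation}\label{eq:dirichlet}
\Var f\le\E[fNf]=\sum_e\nu(e)\,\E(\nabla_ef)^2 .
\end{equation}
The operator $T_s=e^{-sN}$ averages over a resampling of a fraction $1-e^{-s}$ of the edges \citep{LP18}. It acts on matrices entrywise. If $|f|\le1$, then $\E[(T_sf)N(T_sf)]\le1/s$.

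We also use the Efron--Stein decomposition \citep[Chapter 8]{OD14}. For independent variables $z_g$, let $D_gf=f-\E_{z_g}f$. The $D_g$ are commuting orthogonal projections, so any sum of them has nonnegative integer spectrum.

\subsection{Gadgets and probes}
A \emph{gadget} is a finite tree with two additional dangling edges. Attach these edges to outside vertices with spins $a$ and $b$, and let $\psi(a,b)$ be the partition function of the gadget. At zero temperature, $\psi(a,b)$ is its number of optimal configurations; for all gadgets used below, the optimal energy does not depend on $(a,b)$. Put $\osc=\log(\max\psi/\min\psi)$. The gadget is a \emph{probe of strength} $\eps$ if $\psi$ is proportional to $1+\eps h$. These notions depend on the system.

\begin{lemma}\label{lem:gadgets}
Consider two separated systems and $\delta\in(0,1/2)$. There are gadgets $A$ and $B$ such that $A$ is a probe of strength $\eps$ for the first system, $B$ is a probe of strength $\eps'$ for the second, and
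\[
0<|\eps|,|\eps'|\le\delta,\qquad \osc'(A)\cdot\osc(B)\le\delta^2|\eps\eps'| .
\]
\end{lemma}

\begin{proof}
For Potts systems, take a path with $m\ge2$ edges, counting the dangling ones. The transfer matrix has eigenvalues $q-1+e^{-\beta}$ and $-(1-e^{-\beta})$. Hence the path is a probe of strength
\[
\eps_m=\frac{q(-\varrho)^m}{1-(-\varrho)^m}.
\]
For hard-core systems, take a vertex $v$ that carries both dangling edges. Attach to it one leaf and $m$ paths with two edges; we call this an \emph{$m$-decoration} of $v$. Then $\psi=(1+\lambda)(1+2\lambda)^m+\lambda(1+\lambda)^mh$, so this is a probe of strength
\[
\eps_m=\frac{\lambda}{1+\lambda}\,\varrho^m .
\]
Both formulas extend to zero temperature. Indeed, a path with at least two edges can be properly colored for any boundary colors when $q\ge3$, and an occupied decorated vertex can be traded for its leaf.

In both families, $|\eps_m|$ and the oscillation are of order $\varrho^m$. If the two systems are of the same kind, take $A$ and $B$ with indices $m$ and $m'$. Then $\osc'(A)\osc(B)/|\eps\eps'|$ is of order $(\varrho'/\varrho)^{m-m'}$. It suffices to take $m$, $m'$ and $|m-m'|$ large, with the appropriate sign of $m-m'$.

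If the systems are of different kinds, fix one weak probe for each, the Potts path having at least three edges. Add an $r$-decoration to the first and to the last vertex of this path. In the Potts system this multiplies $\psi$ by a constant. In the hard-core system, the weight of the configurations in which a given decorated vertex is occupied is at most $\varrho^r$ times the weight of those in which it is empty. So the hard-core oscillation of the decorated path is at most $2\log(1+\varrho^r)$, and we take $r$ large.
\end{proof}

\section{Proof of chaos}\label{sec:proof}

\subsection{Reduction to two estimates}
We split $C'$ into a part that is stable under resampling and a part that is not. The stable part is a function of the local types.

\begin{proposition}\label{prop:stable}
For every system, every $s>0$ and every $\ell\ge1$,
\[
\limsup_{n\to\infty}\tn{\Pi_\ell^\perp T_sC'}^2\le\frac{2}{s\ell}.
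\]
\end{proposition}

This is proved in Appendix~\ref{app:stable}. The unstable part is invisible to the other system.

\begin{proposition}\label{prop:decoupling}
Under the assumptions of Theorem~\ref{thm:main}, for every $\ell\ge1$,
\[
\lim_{s\to0}\limsup_{n\to\infty}\big|\E\big(\Pi_\ell^\perp C\,\Pi_\ell^\perp,\ (1-T_s)C'\big)\big|=0 .
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $u_a$ and $u'_b$ be the indicator vectors of $\{i:\sigma_i=a\}$ and $\{i:\sigma'_i=b\}$. Put
\[
R_\ell(a,b)=\frac1n\,u_a^\top\Pi_\ell u'_b=\frac1n\sum_i\one\{\sigma_i=a\}\,p_{\sigma'}(b\mid\tau_\ell(i)).
\]
The matrix $(h(\sigma_i,\sigma_j))_{i,j}$ equals $\sum_au_au_a^\top$ for a Potts system. For a hard-core system it equals $u_0u_0^\top$, and $\Pi_\ell^\perp u_1=-\Pi_\ell^\perp u_0$. In all cases,
\begin{equation}\label{eq:Delta}
\E\big\langle(R(a,b)-R_\ell(a,b))^2\big\rangle\le\Delta_\ell:=\E\big(\Pi_\ell^\perp C\,\Pi_\ell^\perp,\ C'\big).
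\end{equation}

Fix $\delta>0$ and set $s_0=1$. Given $s_j$, let $\ell_j=\lceil1/(\delta^2s_j)\rceil$. Then choose $s_{j+1}<s_j$ so small that the upper limit in Proposition~\ref{prop:decoupling}, at depth $\ell_j$ and $s=s_{j+1}$, is at most $\delta$. The operators $T_{s_{j+1}}-T_{s_j}$ are nonnegative functions of $N$ whose sum is at most one. Therefore $\sum_j\tn{(T_{s_{j+1}}-T_{s_j})C'}^2\le1$, and for each $n$ some $j<\lceil\delta^{-2}\rceil$ satisfies $\tn{(T_{s_{j+1}}-T_{s_j})C'}\le\delta$. For this $j$, write
\[
C'=T_{s_j}C'+(T_{s_{j+1}}-T_{s_j})C'+(1-T_{s_{j+1}})C'.
\]
Proposition~\ref{prop:stable}, the Cauchy--Schwarz inequality and the choice of $s_{j+1}$ give
\[
\Delta_{\ell_j}\le\sqrt2\,\delta+\delta+\delta+o(1)\le4\delta
\]
for large $n$. The depth $\ell_j$ may depend on $n$, but it ranges over a fixed finite set and is at least $\delta^{-2}$.

Let $\bar R_\ell(a,b)$ be the average subtracted from $R(a,b)$ in~\eqref{eq:main}. By Proposition~\ref{prop:local} and (L1), $R_\ell-\bar R_\ell\to0$ in probability for each fixed $\ell$. By (L1) again,
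\[
|\bar R_\ell(a,b)-\bar R_{\ell'}(a,b)|\le\E\big|p'_\ell(b\mid\T_\ell)-p'_{\ell'}(b\mid\T_{\ell'})\big|+o(1)
\]
with high probability. By martingale convergence, the expectation on the right tends to zero as $\delta\to0$, uniformly over $\ell,\ell'\ge\delta^{-2}$. Together with~\eqref{eq:Delta}, this proves~\eqref{eq:main}.

If the first system is also at positive temperature, Proposition~\ref{prop:local} gives $\bar R_\ell(a,b)\to\E[p_\ell(a\mid\T_\ell)p'_\ell(b\mid\T_\ell)]$. Letting $\ell\to\infty$ yields~\eqref{eq:limit}.
\end{proof}

\subsection{The idea behind Proposition~\ref{prop:decoupling}}
The graph contains linearly many copies of the gadgets $A$ and $B$, attached at random positions. Let $N_A$ and $N_B$ be the Efron--Stein degrees in the positions of the two families. Moving a probe changes $\log Z$, to first order, by a multiple of an entry of the correlation matrix. Thus $C$ is approximately a gradient of $\log Z$, and $C'$ is approximately a gradient of $\log Z'$.

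By Lemma~\ref{lem:gadgets}, the effect of $B$ relative to $A$ is much weaker in the first system than in the second. Markov's inequality then confines $C$ to the part of the spectrum where $N_B/N_A$ is below some threshold, and $C'$ to the part where it is above twice that threshold. The two parts can meet only at bounded degree, and bounded degree is removed by $1-T_s$.

\section{Proof of spectral decoupling}\label{sec:decoupling}

We prove Proposition~\ref{prop:decoupling}. The depth $\ell$ is fixed, and we write $\Pi=\Pi_\ell$.

\subsection{Preliminary bounds}
To make the positions of the gadgets independent, we look for them in a small reservoir. Let $U\subset[n]$ contain each vertex independently with probability $\eta$, and let $V=[n]\setminus U$. Expectations now include $U$. Let $N_V$ be the Charlier degree in the edges of the induced graph $\G[V]$, and put $T_s^V=e^{-sN_V}$.

Let $\Lambda$ be the orthogonal projection of $\mathbb R^n$ that sets the coordinates in $U$ to zero and, on $V$, subtracts the average over each type class of $\G[V]$ at depth $\ell$. It depends only on $U$ and $\G[V]$, and it annihilates vectors that are constant on $V$.

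\begin{lemma}\label{lem:restrict}
For all $s>0$,
\[
\E\big|\big(\Pi^\perp C\,\Pi^\perp,(1-T_s)C'\big)-\big(\Lambda C\Lambda,(1-T^V_s)C'\big)\big|\le2\sqrt{6\eta c_\ell}+\sqrt{2\eta}.
\]
\end{lemma}

\begin{proof}
Call a vertex bad if its ball meets $U$. The fraction $\gamma$ of bad vertices has mean at most $\eta c_\ell$. A good vertex has the same type in $\G$ and in $\G[V]$.

Let $v\in[0,1]^n$. The average of $v$ over a type class, in either graph, differs from its average over the good vertices of the class by at most the proportion of bad vertices in the class. Hence $|(\Pi^\perp v-\Lambda v)_i|$ is at most one for good $i$, and sums to at most $2\gamma n$ over them. For bad $i$ it is at most two. This gives $|\Pi^\perp v-\Lambda v|^2\le6\gamma n$. Applying this to the rows and columns of $C$, we get
\[
\|\Pi^\perp C\,\Pi^\perp-\Lambda C\Lambda\|\le2\sqrt{6\gamma}.
\]

Next, consider a multi-index $\alpha\ne0$, and let $x|\alpha|$ be its degree in the edges inside $V$. By convexity,
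\[
0\le e^{-sx|\alpha|}-e^{-s|\alpha|}\le1-x .
\]
Also $\E_U(1-x)^2\le\E_U(1-x)\le2\eta$. Thus $\tn{(T^V_s-T_s)C'}^2\le2\eta$, and the lemma follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The cavity method}
Fix $\delta\in(0,1/2)$ and take $A,B,\eps,\eps'$ from Lemma~\ref{lem:gadgets}. Choose $\eta>0$ so that the bound in Lemma~\ref{lem:restrict} is at most $\delta$.

A \emph{copy} of a gadget is a component of $\G[U]$ that is isomorphic to its tree, and whose edges to $V$ are exactly the two dangling edges. By (L1), there is $\alpha_0>0$ such that with high probability we can select $M=\lceil\alpha_0n\rceil$ copies of $A$ and $M$ further copies of $B$. We do this by a rule that looks only at $U$, at $\G[U]$, and at the number of edges from each vertex of $U$ to $V$. The event that the selection fails contributes $o(1)$, and we discard it.

Let $\cC$ be generated by these data and by the endpoints in $V$ of all edges between $U$ and $V$ other than those of the selected copies. Given $\cC$, the positions $z_g\in V^2$ at which the selected copies $g$ are attached are i.i.d.\ uniform. They are independent of $\G[V]$, which keeps its law. We work conditionally on $\cC$, and put
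\[
N_A=\sum_{g\text{ copy of }A}D_g,\qquad N_B=\sum_{g\text{ copy of }B}D_g .
\]
The operators $N_A,N_B,N_V$ commute. For a set $\cS$ of triples of integers, let $P_\cS=\one_\cS(N_A,N_B,N_V)$. For a matrix $Y$, let $Y^\circ$ be its restriction to $V^2$ minus the average of that restriction, extended by zero. Set $\tn{Y}_V^2=\E_\cC\big[|V|^{-2}\sum_{i,j\in V}Y_{ij}^2\big]$. Finally, let $F=\log Z$ and $F'=\log Z'$.

\begin{lemma}\label{lem:cavity}
For every $\cS$,
\begin{align*}
\tn{P_\cS C^\circ}_V&\le2|\eps|+\Big(\frac{\E_\cC\big[F\,N_A\one_\cS(N_A-1,N_B,N_V)F\big]}{M\eps^2}\Big)^{1/2},\\
\tn{P_\cS C'^\circ}_V&\le2|\eps'|+\Big(\frac{\E_\cC\big[F'N_B\one_\cS(N_A,N_B-1,N_V)F'\big]}{M\eps'^2}\Big)^{1/2}.
\end{align*}
\end{lemma}

\begin{proof}
We prove the first bound; the second is obtained by exchanging the roles of the systems. Let $g$ be a selected copy of $A$. A superscript $g$ refers to the graph with this copy deleted, so $F^g$ and $C^g$ do not depend on $z_g$. Summing over the spins of the copy gives
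\[
F=F^g+\text{const}+\log\big(1+\eps\,C^g_{z_g}\big).
\]
This also holds at zero temperature, because the optimal energy of the copy does not depend on the outside spins. Since $-y^2\le\log(1+y)-y\le0$ for $|y|\le1/2$,
\begin{equation}\label{eq:gradient}
\big|D_gF-\eps\,(C^g)^\circ_{z_g}\big|\le\eps^2 .
\end{equation}
Moreover, the marginal of $\mu$ outside the copy is $\mu^g$ tilted by $1+\eps h(\sigma_{z_g})$. Hence $|C_{ij}-C^g_{ij}|\le|\eps|$ for all $i,j\in V$.

Let $P^g_\cS=\one_\cS(N_A-D_g,N_B,N_V)$. This projection does not act on $z_g$, and it agrees with $P_\cS$ on $(C^g)^\circ$. As $z_g$ is uniform on $V^2$, it can serve as the index pair in the norm $\tn{\cdot}_V$. Using~\eqref{eq:gradient},
\[
\tn{P_\cS C^\circ}_V\le|\eps|+\Big(\E_\cC\big(P^g_\cS(C^g)^\circ_{z_g}\big)^2\Big)^{1/2}
\le2|\eps|+\frac1{|\eps|}\Big(\E_\cC\big(P^g_\cS D_gF\big)^2\Big)^{1/2}.
\]
On the range of $D_g$ we have $N_A-D_g=N_A-1$. Therefore
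\[
\sum_g\E_\cC\big(P^g_\cS D_gF\big)^2=\E_\cC\big[F\,N_A\one_\cS(N_A-1,N_B,N_V)F\big],
\]
and we choose $g$ with the smallest summand.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:decoupling}]
Let $\omega,\omega'>0$ be upper bounds for $\osc(B)$ and $\osc'(A)$ with $\omega\omega'\le\delta^2|\eps\eps'|$. Moving a gadget changes the log-partition function by at most its oscillation. Adding an edge changes $F'$ by at most $K$, where $K=\beta'$ or $K=\log(1+\lambda')$. Hence
\begin{equation}\label{eq:energies}
\E_\cC[FN_BF]\le M\omega^2,\qquad \E_\cC[F'N_AF']\le M\omega'^2,\qquad \E_\cC[F'N_VF']\le K^2dn/2 .
\end{equation}
Put $\kappa=\omega|\eps'|/(\omega'|\eps|)$. For a constant $L$ to be chosen, consider the spectral regions
\[
\cS_1=\{\kappa(N_A+1)\le N_B\},\qquad \cS_2=\{N_B+1\le2\kappa N_A\},\qquad \cS_3=\{N_B<2\kappa+1,\ N_V>L\}.
\]
The corresponding multipliers in Lemma~\ref{lem:cavity} satisfy
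\begin{gather*}
N_A\one\{\kappa N_A\le N_B\}\le N_B/\kappa,\qquad N_B\one\{N_B\le2\kappa N_A\}\le2\kappa N_A,\\
N_B\one\{N_B<2\kappa+2,\ N_V>L\}\le(2\kappa+2)N_V/L .
\end{gather*}
We have $\omega^2/(\kappa\eps^2)=\kappa\omega'^2/\eps'^2=\omega\omega'/|\eps\eps'|\le\delta^2$. So Lemma~\ref{lem:cavity} and~\eqref{eq:energies} give
\begin{equation}\label{eq:three}
\tn{P_{\cS_1}C^\circ}_V\le3\delta,\qquad \tn{P_{\cS_2}C'^\circ}_V\le4\delta,\qquad \tn{P_{\cS_3}C'^\circ}_V\le3\delta,
\end{equation}
provided $L\ge(\kappa+1)K^2d/(\alpha_0\eps'^2\delta^2)$. We fix such an $L$; it does not depend on $n$.

Since $\Lambda$ vanishes on $U$ and annihilates constants on $V$,
\[
\big(\Lambda C\Lambda,(1-T_s^V)C'\big)=\big(\Lambda C^\circ\Lambda,(1-T_s^V)C'^\circ\big).
\]
Split the conditional expectation of the right-hand side over the regions $\cS_1$, $\cS_2\setminus\cS_1$, and the complement $\cS_0$ of $\cS_1\cup\cS_2$. The three projections act only on the positions $z_g$. They therefore commute with $T_s^V$ and with multiplication by $\Lambda$. All matrices involved have $\tn{\cdot}_V$-norm at most one, so by~\eqref{eq:three} the first two regions contribute at most $3\delta$ and $4\delta$.

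On $\cS_0$ we have $N_B<\kappa N_A+\kappa<(N_B+1)/2+\kappa$, that is, $N_B<2\kappa+1$. The part of $\cS_0$ with $N_V>L$ thus lies in $\cS_3$, and contributes at most $3\delta$. On the remaining part, $1-T_s^V$ has norm at most $sL$. With Lemma~\ref{lem:restrict}, we conclude that
\[
\limsup_{n\to\infty}\big|\E\big(\Pi^\perp C\,\Pi^\perp,(1-T_s)C'\big)\big|\le11\delta+sL .
\]
Let $s\to0$ and then $\delta\to0$.
\end{proof}

\section{Convergence of the local marginals}\label{sec:local}

We now prove Proposition~\ref{prop:local}. Fix a system at positive temperature, a depth $\ell$, a tree type $\tau_0$ and a spin $a$. By (L1), it suffices to show that
\[
X=\frac1n\sum_{i=1}^n\one\{\tau_\ell(i)=\tau_0,\ \sigma_i=a\}
\]
converges in probability to a constant. We couple a field to $X$ on a sparse random set, and use interpolation to show that the free energy has no corner at zero field.

Let $S\subset[n]$ contain each vertex independently with probability $\zeta$, and put
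\[
X_S=\frac1{\zeta n}\sum_{i\in S}\one\{\tau_\ell(i)=\tau_0,\ \sigma_i=a\},\qquad Z_n(\theta)=Z\,\big\langle e^{\theta\zeta nX_S}\big\rangle,\quad|\theta|\le1 .
\]
For fixed external fields of size at most one, adding an edge changes the log-partition function by at most a constant that depends only on the system.

\subsection{The interpolation bound}
The next lemma is the sparse form of the interpolation of \citet{GT02}, due to \citet{FL03} and \citet{BGT13}; see \citet{CDGS13} for the Potts model. We include the short proof.

\begin{lemma}\label{lem:interp}
Fix a graph with external fields, and disjoint nonempty vertex sets $W_1,W_2$. Let $W=W_1\cup W_2$ and $x_k=|W_k|/|W|$. In the split model, add Poisson$(x_km)$ edges with uniform endpoints in $W_k$, for $k=1,2$. In the merged model, add Poisson$(m)$ edges with uniform endpoints in $W$. Then $\E\log Z$ is at least as large in the merged model as in the split model.
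\end{lemma}

\begin{proof}
An edge has weight $1-k(\sigma_i,\sigma_j)$, where $k(a,b)$ is $(1-e^{-\beta})\one\{a=b\}$ or $ab$. Both kernels are positive semidefinite. Adding the edge $ij$ changes $\log Z$ by
\[
J_{ij}=-\sum_{r\ge1}\frac1r\,\langle k(\sigma_i,\sigma_j)\rangle^r .
\]
By the Schur product theorem, $J$ is negative semidefinite. Let $w_k$ be the uniform probability vector on $W_k$, and let $w=x_1w_1+x_2w_2$. Interpolate linearly between the two Poisson intensities. The derivative of $\E\log Z$ is
\[
m\,\E\big[w^\top Jw-x_1w_1^\top Jw_1-x_2w_2^\top Jw_2\big],
\]
which is nonnegative by concavity.
\end{proof}

\subsection{Interpolation with frozen neighborhoods}
The field in $Z_n(\theta)$ depends on the graph, so Lemma~\ref{lem:interp} cannot be applied directly. We first freeze the balls around $S$.

Let $\cT\ni\tau_0$ be a finite set of tree types, and let $\zeta\le1/(2c_\ell)$. Build a graph on $n$ vertices from $\lfloor\zeta n\pi(\tau)\rfloor$ disjoint copies of each $\tau\in\cT$, together with isolated vertices. The vertices at depth less than $\ell$ in a copy are called \emph{inner}, and the others form the set $W$. Add Poisson edges at rate $d/(2n)$ for each ordered pair in $W^2$. Let $Z_n^*(\theta)$ be the partition function of this graph, with a factor $e^{\theta\one\{\sigma_i=a\}}$ at the root $i$ of every copy of $\tau_0$.

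\begin{lemma}\label{lem:smooth}
The limit $f(\theta)=\lim n^{-1}\E\log Z_n^*(\theta)$ exists, and $f(\theta)+f(-\theta)-2f(0)\le\zeta\theta^2$.
\end{lemma}

\begin{proof}
We have $|W|=wn+O(1)$ for a constant $w\ge1/2$, so the mean number of Poisson edges is $dw^2n/2+O(1)$. Apply Lemma~\ref{lem:interp} to the disjoint union of two such models of sizes $n_1$ and $n_2$. Rounding affects $O(1)$ trees and, on average, $O(1)$ edges. Hence $\E\log Z_n^*(\theta)$ is superadditive in $n$ up to $O(1)$, and the limit exists.

Now merge two models of size $n$ with fields $\theta$ and $-\theta$. Up to $O(1)$, the result is the model of size $2n$ in which half of the roots of the copies of $\tau_0$ have field $\theta$ and the other half have field $-\theta$. These copies are exchangeable. So we may replace the signs by independent uniform signs, at a cost of $O(\sqrt n)$. There are at most $2\zeta n$ such roots, and Jensen's inequality in the signs gives
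\[
\E\log Z_n^*(\theta)+\E\log Z_n^*(-\theta)\le\E\log Z_{2n}^*(0)+2\zeta n\log\cosh\theta+O(\sqrt n).
\]
Divide by $n$ and use $\log\cosh\theta\le\theta^2/2$.
\end{proof}

\begin{lemma}\label{lem:compare}
For every $\delta>0$, one can choose $\cT$ and $\zeta>0$ so that, for all $|\theta|\le1$,
\[
\limsup_{n\to\infty}\big|n^{-1}\E\log Z_n(\theta)-f(\theta)\big|\le\delta\zeta .
\]
\end{lemma}

\begin{proof}
Reveal $S$ and the balls $B_\ell(i)$ for $i\in S$. Call a vertex inner if it is at distance less than $\ell$ from $S$. The revealed data determine the fields and all edges that meet an inner vertex. Given these data, the edges among the other vertices are Poisson with their original rates.

In both models, then, the conditional mean of the log-partition function is the same function of a fixed graph, its fields and its set of inner vertices. This function is invariant under relabeling. It changes by at most a constant when we alter one edge or one field. The same is true when we alter the inner status of one vertex, since this affects at most $d$ Poisson edges on average.

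Call $i\in S$ good if $\tau_\ell(i)\in\cT$ and no other vertex of $S$ lies within distance $2\ell$. The ball of a good vertex is a component of the revealed graph, with the same inner vertices and field as a frozen copy. Let $\delta_1>0$. By (L1) and the uniform integrability of the ball sizes, we can take $\cT$ large and then $\zeta$ small so that the following hold for large $n$:
\begin{itemize}
\item the expected total size of the balls of the vertices of $S$ that are not good is at most $\delta_1\zeta n$;
\item if $m_\tau$ is the number of good vertices of type $\tau$, then $\sum_{\tau\in\cT}|\tau|\,\E|m_\tau-\zeta n\pi(\tau)|\le\delta_1\zeta n$.
\end{itemize}
Here size counts both vertices and edges. Thus $O(\delta_1\zeta n)$ alterations, on average, turn the revealed structure into the frozen one. The implied constant is absolute, so it suffices to take $\delta_1$ small.
\end{proof}

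\subsection{Convergence in probability}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Fix $\theta\in(0,1)$ and apply Lemma~\ref{lem:compare} with $\delta=\theta^2$. By (L2), adding an edge changes $\log Z_n(\cdot)$ by $O(1)$, and so does changing $S$ at one vertex. By~\eqref{eq:dirichlet} and the Efron--Stein inequality, its variance is $O(n)$. Hence, with high probability,
\[
\frac1n\log\big\langle e^{\pm\theta\zeta nX_S}\big\rangle\le f(\pm\theta)-f(0)+3\theta^2\zeta .
\]
By Markov's inequality, $X_S$ lies with high probability in the interval
\[
\Big[\frac{f(0)-f(-\theta)}{\zeta\theta}-4\theta,\ \ \frac{f(\theta)-f(0)}{\zeta\theta}+4\theta\Big].
\]
This interval does not depend on $n$, and by Lemma~\ref{lem:smooth} its length is at most $9\theta$. The set $S$ is independent of $(\G,\sigma)$, so $X_S-X\to0$ in probability. Since $\theta$ is arbitrary, $X$ converges in probability to a constant. For the Potts model the law of $X$ does not depend on the color $a$, so the constant is $\pi(\tau_0)/q$.
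\end{proof}

\section{Conclusion}
We have shown that colorings and independent sets of a sparse Erd\H{o}s--R\'enyi graph are chaotic in temperature at all degrees. Samples from two separated systems are related only through the local structure of the graph, even if one of them is a ground state.

The argument gives no useful rate, and the smallest change of temperature that produces chaos remains to be found. It also relies on the presence of long induced paths and pendant trees. Random regular graphs contain no such probes, and the corresponding question for them is left open.

\appendix

\section{Proof of Proposition~\ref{prop:stable}}\label{app:stable}

Let $Y=T_sC'$. Its entries lie in $[0,1]$, and it is equivariant under relabeling of the vertices. Let $i,j,k$ be independent uniform vertices, and put
\[
I=\sum_e\nu(e)(\nabla_eY_{ij})^2 .
\]
Then $\E I\le1/s$ and $I\le dn/2$. Let $I_t$ be the part of this sum over the $e$ whose nearest endpoint is at distance exactly $t$ from $i$, so that $\sum_tI_t\le I$. We claim that for fixed $t\ge1$ and $\delta>0$,
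\begin{equation}\label{eq:claim}
\tn{\Pi_t^\perp Y}^2\le\delta+2(1+\delta)\,\E I_t+o(1).
\end{equation}
The left-hand side is nonincreasing in $t$. Averaging over $t=1,\dots,\ell$ and letting $\delta\to0$ therefore proves the proposition.

\emph{Reduction to pairs of balls.} Writing the variance within a class as an average over pairs,
\[
\tn{\Pi_t^\perp Y}^2=\sum_\tau\E\Big[\frac{n}{2n_\tau}\,\one\{\tau_t(i)=\tau_t(k)=\tau\}\,(Y_{ij}-Y_{kj})^2\Big].
\]
Choose a finite set $\cT$ of tree types of total $\pi$-mass at least $1-\delta$. Let $E_\tau$ be the event that $B_t(i)$ and $B_t(k)$ both have type $\tau$, are vertex-disjoint, and do not contain $j$. By (L1),
\begin{equation}\label{eq:pairs}
\tn{\Pi_t^\perp Y}^2\le\delta+o(1)+\sum_{\tau\in\cT}\frac1{2\pi(\tau)}\,\E\big[\one_{E_\tau}(Y_{ij}-Y_{kj})^2\big].
\end{equation}

\emph{Switching.} Let $\cF$ be generated by $i,j,k$, the two labeled balls, and all edges that avoid both balls. The unrevealed edges are those that meet one of the balls but have no endpoint at distance less than $t$ from $i$ or $k$. Given $\cF$, their multiplicities are independent Poisson variables with the original means.

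On $E_\tau$, choose an involution of $[n]$ that exchanges the two rooted balls isomorphically and fixes all other vertices. It preserves the conditional law of $\G$. By equivariance, $Y_{ij}$ and $Y_{kj}$ then have the same conditional law. The conditional form of~\eqref{eq:dirichlet} gives
\[
\E\big[(Y_{ij}-Y_{kj})^2\mid\cF\big]\le4\Var(Y_{ij}\mid\cF)\le4\,\E[I_t+I'\mid\cF]\qquad\text{on }E_\tau,
\]
where $I'$ is the part of $I$ over the $e$ that meet $B_t(k)$.

\emph{Averaging over $k$.} The vertex $k$ is independent of $(\G,i,j)$. With probability $1-o(1/n)$, all degrees are at most $\log n$, and then any given $e$ meets the balls of $O(\log^tn)$ vertices. Since $\E I\le1/s$ and $I=O(n)$, it follows that $\E I'=o(1)$. Finally, (L2) and the bound $I=O(n)$ give
\[
\E[\one_{E_\tau}I_t]\le\E\Big[\frac{n_\tau}{n}\,\one\{\tau_t(i)=\tau\}\,I_t\Big]\le(1+\delta)\,\pi(\tau)\,\E\big[\one\{\tau_t(i)=\tau\}\,I_t\big]+o(1).
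\]
Inserting these estimates into~\eqref{eq:pairs} proves~\eqref{eq:claim}.\qed

\end{document}
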